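\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand{\nm}[2]{\|{#1}\|_{A^{#2}}}
\newcommand{\Lim}{\operatorname{Lim}}

\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\textup{\theenumi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Incomplete translates with a zero-free Fourier transform]
{Incompleteness of translates in $L^p(\mathbb{R})$ of functions
with a zero-free Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Suppose that $g \in L^p(\mathbb{R})$ has a continuous Fourier transform with no zeros. For $p=1$ and $p=2$, Wiener's theorems imply that the translates of $g$ span $L^p(\mathbb{R})$. We prove that this fails for every $1<p<2$. (i) We construct a function $g \in \bigcap_{p>1} L^p(\mathbb{R})$ with a continuous, strictly positive Fourier transform, whose translates are incomplete for all $1<p<2$. (ii) We determine exactly how smooth the Fourier transform must be for its zero set to decide completeness: a modulus of continuity $\omega$ suffices if and only if $\sum n^{-p/2}\omega(1/n)^p<\infty$. If the series diverges, in particular for the H\"older exponent $1/p-1/2$, there is a counterexample whose transform has the modulus of a Gaussian. As an application, we give a negative answer to a question of Brown and Shields in the spaces $\ell^p_A$, $1<p<2$.
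\end{abstract}

\maketitle


\section{Introduction}

\subsection{}
A function $g \in L^p(\R)$ is called \emph{cyclic} if its translates
\[
\{g(x-\lambda)\}, \quad \lambda \in \R,
\]
span $L^p(\R)$. Wiener \cite{Wie32} described the cyclic functions for $p=1$ and $p=2$ by the zero set of the Fourier transform $\ft g$. This set must be empty in the first case, and of measure zero in the second. He asked what happens for other exponents, and expected the zero set to provide the answer also for $1<p<2$, see \cite[p.~93]{Wie32}.

The problem was studied by Segal \cite{Seg44}, Beurling \cite{Beu51}, Pollard \cite{Pol51}, Herz \cite{Her57} and Newman \cite{New64}, mainly for functions which are in addition integrable. Let $1<p<2$ and $q=p/(p-1)$. A function $g \in (L^1 \cap L^p)(\R)$ is cyclic in $L^p(\R)$ provided that
\begin{equation}
\label{eq:U}
\text{no nonzero $u \in L^q(\R)$ has $\ft u$ supported in the zero set of $\ft g$.}
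\end{equation}
This holds if the zero set has Hausdorff dimension less than $2/q$ \cite{Beu51}, and of course if it is empty. When $\ft g$ is also H\"older continuous, condition \eqref{eq:U} is necessary as well \cite{Her57}.

\subsection{}
Lev and Olevskii \cite{LO08} showed that in general the zero set does not characterize cyclicity. For each $1<p<2$ they found two functions in $L^p(\R)$, only one of them cyclic, whose Fourier transforms are continuous and have the same zeros. In \cite{LO11} they obtained such a pair in $(L^1 \cap L^p)(\R)$.

These examples rest on the construction of a special, rather large, set of zeros. They leave open the possibility that the sufficiency part of Wiener's theorems survives, that is, that a small enough zero set always forces cyclicity. The basic case is the following one.

\medskip
\emph{Let $g \in L^p(\R)$, $1<p<2$, and suppose that $\ft g$ is continuous and has no zeros. Must $g$ be cyclic?}
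\medskip

The answer is affirmative at both endpoints $p=1$ and $p=2$, and for all $p$ if $g$ is integrable. To our knowledge, the general case has remained open. A related problem is to find the precise smoothness of $\ft g$ under which the zero set does characterize the cyclic functions of $L^p(\R)$. In this paper we settle both problems.


\section{Results}

\subsection{}
The first result answers the question in the negative, by one example which serves all the exponents.

\begin{thm}
\label{thm:A}
There is a function $g \in \bigcap_{p>1} L^p(\R)$ such that $\ft g$ is continuous and strictly positive on $\R$, but $g$ is not cyclic in $L^p(\R)$ for any $1<p<2$.
\end{thm}

In particular, the integrability assumption cannot be removed from Beurling's theorem. We will in fact prove more: there is a convolution operator on $\Z$ with a real continuous symbol, hence bounded and self-adjoint on $\ell^2(\Z)$, for which every complex number is an eigenvalue with an eigenvector in $\bigcap_{q>2}\ell^q(\Z)$.

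\subsection{}
By a \emph{modulus of continuity} we mean a continuous, nondecreasing, subadditive function $\omega$ on $[0,\infty)$ which vanishes only at the origin. Let $H^\omega$ be the class of bounded functions $F$ on $\R$ such that $|F(s)-F(t)| \le C \omega(|s-t|)$ for some constant $C$.

\begin{thm}
\label{thm:B}
Let $1<p<2$, let $\omega$ be a modulus of continuity, and consider the series
\begin{equation}
\label{eq:series}
\sum_{n=1}^{\infty} n^{-p/2} \, \omega(1/n)^p.
\end{equation}
\begin{enumerate}
\item \label{B:i} If the series converges, then a function $g \in L^p(\R)$ with $\ft g \in H^\omega$ is cyclic if and only if \eqref{eq:U} holds.
\item \label{B:ii} If the series diverges, then there is a non-cyclic $g \in L^p(\R)$ such that $\ft g \in H^\omega$ and $|\ft g(t)| = e^{-\pi t^2}$ for all $t \in \R$.
\end{enumerate}
\end{thm}

Part \ref{B:i} is classical in substance. It uses the Bernstein--Sz\'asz inequality and a contraction argument in the spirit of \cite{Beu51}; compare also \cite{Her57} and the multiplier theorem in \cite{Hir59}. The new assertion is part \ref{B:ii}. Since the Gaussian is cyclic, it shows that when \eqref{eq:series} diverges, cyclicity is determined neither by the zeros of $\ft g$ nor by its modulus.

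For example, Wiener's prediction is true for transforms satisfying a H\"older condition of order greater than $1/p-1/2$, and it is false for the order $1/p-1/2$.

\subsection{}
We give two applications. Let $\ell^p_A$ be the space of analytic functions in the unit disc with Taylor coefficients in $\ell^p$. In a Banach space of analytic functions, $f$ is called cyclic if its polynomial multiples are dense. Brown and Shields \cite[Question 3]{BS84} asked whether, in such a space, a function whose modulus dominates that of a cyclic function must itself be cyclic. The answer is affirmative in the Hardy and Bergman spaces, although the latter contain invertible non-cyclic functions \cite{BH97}. In $\ell^p_A$ it is negative, even if the dominated function is a constant.

\begin{cor}
\label{cor:BS}
For every $\eps>0$ there is a function $f \in \bigcap_{p>1} \ell^p_A$, continuous in the closed disc and satisfying $|f-1|<\eps$ there, which is not cyclic in $\ell^p_A$ for any $1<p<2$.
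\end{cor}

(This question is different from the Brown--Shields conjecture on outer functions in the Dirichlet space, for which a counterexample was recently given in \cite{CFG26}.)

The second application concerns orthonormal bases.

\begin{cor}
\label{cor:ON}
Let $1<p<2$. There is a sequence in $\ell^p(\Z)$ whose translates form an orthonormal basis of $\ell^2(\Z)$ but do not span $\ell^p(\Z)$. There is also $\psi \in (L^p \cap L^\infty)(\R)$ such that $\{2^{j/2}\psi(2^j x-k)\}_{j,k \in \Z}$ is an orthonormal basis of $L^2(\R)$ which does not span $L^p(\R)$.
\end{cor}

\subsection{}
Section \ref{sec:prelim} contains the notation and a reduction to the circle. Theorem \ref{thm:A} and Corollary \ref{cor:BS} are proved in Section \ref{sec:eigen}. The two parts of Theorem \ref{thm:B} are proved in Sections \ref{sec:pos} and \ref{sec:unimod} respectively, and Corollary \ref{cor:ON} in Section \ref{sec:unimod}. These three sections are independent of each other.


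\section{Preliminaries}
\label{sec:prelim}

\subsection{}
We write $\T = \R/\Z$ and $\ft g(t) = \int g(x) e^{-2\pi i tx}dx$. For $1 \le r \le \infty$, let $A^r(\T^d)$ be the space of distributions $f$ for which the norm $\nm{f}{r} = \|\ft f\,\|_{\ell^r(\Z^d)}$ is finite. The Wiener algebra is $A = A^1$, and $\|\cdot\|_\infty$ is the supremum norm.

The norm $\nm{f}{r}$ does not increase with $r$. It is unchanged by complex conjugation, by multiplication by a character, and by a dilation $f(t) \mapsto f(nt)$. We have
\[
\nm{fg}{r} \le \|f\|_A \, \nm{g}{r},
\]
and if $f$ and $g$ depend on disjoint sets of variables, then $\nm{fg}{r} = \nm{f}{r}\nm{g}{r}$.

\subsection{}
Let $1<p<2$ and $1/p+1/q=1$. The product of $f \in A^p(\T)$ and $S \in A^q(\T)$ is defined by $\ft{fS} = \ft f * \ft S$. By H\"older's inequality,
\begin{equation}
\label{eq:holder}
\nm{fS}{\infty} \le \nm{f}{p} \nm{S}{q}.
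\end{equation}
The equality $fS=0$ says that the sequence $\{\ft S(-n)\}$ annihilates all the translates of $\ft f$.

\begin{lem}
\label{lem:line}
Let $f \in A^p(\T)$, and assume that $fS=0$ for some nonzero $S \in A^q(\T)$. Then the function $g$ defined by $\ft g(t) = e^{-\pi t^2} f(t)$ belongs to $L^p(\R)$ and is not cyclic there.
\end{lem}

\begin{proof}
Let $G(x) = e^{-\pi x^2}$. Then $g(x) = \sum \ft f(n) G(x+n)$, so $g \in L^p(\R)$. Likewise $u(x) = \sum \ft S(n) G(x+n)$ is in $L^q(\R)$, and $u \ne 0$ since $\ft u = G \cdot S$. By absolute convergence,
\[
(g*u)(x) = \sum_n (\ft f * \ft S)(n) \, (G*G)(x+n) = 0 .
\]
Hence $u(-x)$ annihilates all the translates of $g$.
\end{proof}

\subsection{}
\label{sec:sep}
We use the standard device of separation of spectra in two forms. First, the substitution
\begin{equation}
\label{eq:subst}
F(t_0,t_1,\dots,t_d) \longmapsto F(t,\nu t,\dots,\nu^d t),
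\end{equation}
where $\nu$ is a positive integer, is an algebra homomorphism $A(\T^{d+1}) \to A(\T)$ of norm one which commutes with conjugation. If $\nu>2L$, then the map $k \mapsto \sum k_j \nu^j$ is injective on the integer points of $[-L,L]^{d+1}$, and is positive at those with $k_d>0$. So for trigonometric polynomials with spectrum in this cube, \eqref{eq:subst} preserves the mean value and all the $A^r$ norms.

\begin{lem}
\label{lem:sep}
Let $u_n \in A^r(\T)$ be $1/n$-periodic and satisfy $\nm{u_n}{r} \le K$. Then for every $g \in A(\T)$ we have $\limsup_{n \to \infty} \nm{g u_n}{r} \le K \nm{g}{r}$.
\end{lem}

\begin{proof}
Let $g_n$ be the part of the Fourier series of $g$ with frequencies in $(-n/2,n/2)$. Then $\nm{g_n u_n}{r} = \nm{g_n}{r}\nm{u_n}{r}$, while $\nm{(g-g_n)u_n}{r} \le K\|g-g_n\|_A \to 0$.
\end{proof}

\subsection{}
Put $\omega_F(\delta) = \sup_{|s-t| \le \delta}|F(s)-F(t)|$. The class $H^\omega$ is a Banach algebra with the norm
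\[
\|F\|_\omega = \|F\|_\infty + \sup_{\delta>0} \omega_F(\delta)/\omega(\delta).
\]
Functions on $\T$ are regarded as periodic functions on $\R$. Subadditivity of $\omega$ gives $\|F(n\,\cdot)\|_\omega \le n \|F\|_\omega$ for positive integers $n$, and also
\begin{equation}
\label{eq:quasi}
\omega(\delta') \min\{1, \delta/\delta'\} \le 2\omega(\delta), \quad \delta,\delta'>0.
\end{equation}
In particular, $H^\omega$ contains all bounded Lipschitz functions.

Let $1<p<2$ and $\alpha = 1/p-1/2$. The series \eqref{eq:series} converges if and only if
\begin{equation}
\label{eq:cj}
\sum_{j \ge 0} c_j^p < \infty, \quad \text{where} \quad c_j = 2^{j\alpha}\omega(2^{-j}).
\end{equation}
The Bernstein--Sz\'asz inequality (see \cite[Chapter VI, \S 3]{Zyg59}) states that
\begin{equation}
\label{eq:szasz}
\nm{F}{p} \le C\|F\|_\infty + C \Big( \sum_{j \ge 0} \big(2^{j\alpha} \omega_F(2^{-j})\big)^p \Big)^{1/p}
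\end{equation}
for continuous $F$ on $\T$. It also holds on $\R$, where $A^p(\R)$ is the space of Fourier transforms of $L^p$ functions with the inherited norm, provided that $F$ is supported in a fixed compact set on which $C$ may depend. Indeed, in both cases Plancherel's theorem applied to $F(t+2^{-j})-F(t)$ bounds the $L^2$ norm of $\ft F$ on $2^{j-2} \le |x| \le 2^{j-1}$ by $C\omega_F(2^{-j})$, and \eqref{eq:szasz} follows by H\"older's inequality.


\section{Eigenvalues outside the range of a continuous function}
\label{sec:eigen}

\subsection{}
A function on $\T$ will be called \emph{analytic} if its spectrum consists of positive integers. Theorem \ref{thm:A} and Corollary \ref{cor:BS} are consequences of the next statement.

\begin{thm}
\label{thm:eigen}
For every $0<\eps<1$ there is a real continuous function $h \in \bigcap_{p>1} A^p(\T)$ with $\|h\|_\infty<\eps$, such that for every $\zeta \in \C$ the equation
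\[
hS = \zeta S
\]
has a solution $S \in \bigcap_{q>2}A^q(\T)$ with $\ft S(0)=1$. The same is true with ``analytic'' in place of ``real''.
\end{thm}

Indeed, take $f = 1+h$ and $\zeta=-1$, so that $fS=0$. In the real case $f$ is positive, and Lemma \ref{lem:line} yields Theorem \ref{thm:A}. In the analytic case, $F \mapsto \sum \ft F(n)\ft S(-n)$ is a bounded functional on $\ell^p_A$, $1<p<2$, which vanishes on the polynomial multiples of $f$ but not on the constants. This gives Corollary \ref{cor:BS}.

The proof starts from a variant of Malliavin's idea \cite{Mal59} of building distributions from unimodular functions with small Fourier coefficients. If $|v|=1$ and $\nm{v^n}{q}$ decreases faster than exponentially, then $\sum_{n \in \Z} \zeta^{-n}v^n$ is an eigenvector of multiplication by $v$, for any $\zeta \ne 0$. To obtain a continuous function we use truncated series of this kind, each of which corrects the error left by the previous one. For inductive constructions with separated spectra in $A^p$ spaces, see \cite{LO11} and \cite{LT25}. As in the latter paper, the exponents will vary from step to step.

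\subsection{}
In the following two lemmas, $p$ and $q$ need not be conjugate.

\begin{lem}
\label{lem:v}
Let $1<p<2<q$ and $0<\eta \le 1$. There is $K \ge 1$ such that for every positive integer $N$ there are $d$ and $v \in A(\T^d)$ with the following properties:
\begin{enumerate}
\item $|v|=1$, and $v^n$ has mean zero for every integer $n \neq 0$;
\item $\nm{v}{p} \le K$;
\item $\nm{v^n}{q} \le \eta/|n|!$ for $1 \le |n| \le 2N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u_s(\theta) = \exp(is\cos 2\pi\theta)$. Then $\nm{u_s}{q} \le \nm{u_s}{2} = 1$. For $s \ne 0$ the inequality is strict, since $u_s$ is not a multiple of a character. By continuity,
\[
\rho := \max_{1 \le |s| \le 2} \nm{u_s}{q} < 1.
\]
If $0<s\le 1$ then $|\ft{u_s}(0)| \le 1$ and $\|u_s-1\|_A \le e^s-1 \le 2s$, so that $\nm{u_s}{p}^p \le 1+4s^p$.

Fix an integer $M$ with $4\rho^M \le \eta$. Let $v$ be a product of functions of separate variables, consisting of one factor $e^{2\pi i\theta_1}$ and, for each $j \ge 0$ with $2^j \le 2N$, of $M(j+1)2^j$ copies of $u_{2^{-j}}$. Property (i) is clear. Property (ii) follows from
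\[
\nm{v}{p}^p \le \exp\Big(4M\sum_{j \ge 0}(j+1)2^{j(1-p)}\Big) < \infty.
\]
Finally, let $2^j \le |n| < 2^{j+1}$ and $|n| \le 2N$. Then $\nm{v^n}{q} \le \rho^{M(j+1)2^j}$, while $|n|! \le 4^{(j+1)2^j}$. This gives (iii).
\end{proof}

\subsection{}
We measure the error in the equation $fS=0$ by the quantity
\[
E_{r,\lambda}(f,S) = \sum_{m=1}^{\infty} \frac{\lambda^m}{m!} \nm{f^m S}{r}, \quad f,S \in A.
\]
It is uniformly continuous on bounded subsets of $A \times A$. By a \emph{normalized family} we mean a polynomial $S_\zeta = \sum_{j=0}^J \zeta^j S^{(j)}$ in $\zeta \in \C$, whose coefficients are trigonometric polynomials on $\T$, such that $S_\zeta$ has mean $1$ for every $\zeta$.

\begin{lem}
\label{lem:step1}
Let $1<p<2<q$ and $0<\eta\le 1$. There is $\lambda = \lambda(p,q,\eta) \ge 1$ with the following property. Given a trigonometric polynomial $h$, a normalized family $S_\zeta$, and $R,\mu,\delta>0$, there exist a trigonometric polynomial $h'$ and a normalized family $S'_\zeta$ such that
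\begin{enumerate}
\item \label{s1:i} $h'-h$ is real or, if we prefer, analytic;
\item \label{s1:ii} $\|h'-h\|_\infty<\eta$ and $\nm{h'-h}{p}<\eta$;
\item \label{s1:iii} for all $\zeta \in \C$ and $r \ge q$,
\[
\nm{S'_\zeta-S_\zeta}{r} \le 41\eta \big( \nm{S_\zeta}{r} + E_{r,\lambda}(h-\zeta,S_\zeta) \big);
\]
\item \label{s1:iv} $E_{q,\mu}(h'-\zeta,S'_\zeta)<\delta$ for $|\zeta| \le R$.
\end{enumerate}
\end{lem}

It is essential that $\lambda$ does not depend on $h$, $S_\zeta$, $R$, $\mu$ or $\delta$.

\begin{proof}
Take $K$ from Lemma \ref{lem:v}, and set $a = \eta/(2K)$ and $\lambda = 3/a$. Let $N$ be large, and let $v$ be the corresponding function. We first work on the torus $\T \times \T^d \times \T$ with variables $(t,\theta,s)$, where $h$ and $S_\zeta$ depend on $t$, and $v$ on $\theta$. Let $z=1$ in the real case and $z = e^{2\pi i s}$ in the analytic case. Put
\[
x = \bar z\,(h-\zeta)/a, \qquad y = (v+v^{-1})/2,
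\]
and define
\[
h' = h - azy, \qquad S'_\zeta = S_\zeta \sum_{|n| \le N} T_{|n|}(x)\, v^n .
\]
Here $T_n$ are the Chebyshev polynomials: $T_0=1$, $T_1=x$ and $T_{n+1} = 2xT_n - T_{n-1}$. We have $|T_n(0)| \le 1$, and the moduli of the coefficients of $T_n$ sum to at most $3^n$.

Condition \ref{s1:ii} holds by the choice of $a$. The mean of $S'_\zeta$ is $1$, since integration in $\theta$ removes the terms with $n \ne 0$. For $r \ge q$ we have
\[
\nm{S'_\zeta-S_\zeta}{r} \le 2\sum_{n=1}^{N} \frac{\eta}{n!}
\Big( \nm{S_\zeta}{r} + 3^n \sum_{m=1}^{n} a^{-m} \nm{(h-\zeta)^m S_\zeta}{r} \Big).
\]
As $\sum_{n \ge m} 3^n/n! \le e^3 \, 3^m/m!$ and $2e^3<41$, we obtain \ref{s1:iii}.

To prove \ref{s1:iv}, note that $h'-\zeta = az(x-y)$, and that the recurrence relation gives
\begin{equation}
\label{eq:cheb}
\begin{aligned}
2(x-y)\sum_{|n| \le N}T_{|n|}(x)v^n &= T_{N+1}(x)(v^N+v^{-N}) \\
&\qquad - T_N(x)(v^{N+1}+v^{-N-1}).
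\end{aligned}
\end{equation}
Choose $D \ge 1$, independent of $N$, such that $\|x\|_A \le D$ and $\|S_\zeta\|_A \le D$ for $|\zeta| \le R$. Let $B=(3D)^2$. For these $\zeta$ and every $m \ge 1$, it follows from \eqref{eq:cheb} that
\[
(h'-\zeta)^m S'_\zeta = \sum_{N-m \le |n| \le N+m} b_n v^n,
\]
where the functions $b_n$ do not depend on $\theta$, and
\[
\sum_n \|b_n\|_A \le 2D(D+1)^{m-1}(3D)^{N+1} \le B^{N+m}.
\]
If $m \le N/2$, then $\nm{v^n}{q} \le 1/\lceil N/2\rceil!$ for all $n$ in the sum. If $m>N/2$, we use $\nm{v^n}{q} \le \nm{v^n}{2}=1$ and $B^{N+m} \le B^{3m}$. Therefore
\[
E_{q,\mu}(h'-\zeta,S'_\zeta) \le \frac{e^{\mu B}B^N}{\lceil N/2\rceil!} + \sum_{m>N/2}\frac{(\mu B^3)^m}{m!}, \quad |\zeta| \le R.
\]
We fix $N$ so large that the right hand side is less than $\delta/3$.

It remains to return to the circle. Replace $h'$ and $S'_\zeta$ by cubic partial sums of their Fourier series. If the order is high enough, this does not increase $\nm{S'_\zeta-S_\zeta}{r}$, keeps \ref{s1:ii} and the mean of $S'_\zeta$, and leaves the error in \ref{s1:iv} less than $\delta/2$. Now apply the substitution \eqref{eq:subst}, with $s$ as the last variable. Choose $m_0$ such that
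\[
\sum_{m>m_0}\frac{\mu^m}{m!}\|h'-\zeta\|_A^m\|S'_\zeta\|_A<\delta/2, \quad |\zeta| \le R.
\]
This bounds the tail of the series $E_{q,\mu}$ after the substitution, for every $\nu$. If $\nu$ is large, then the first $m_0$ terms of that series are preserved, and so are the mean of $S'_\zeta$ and conditions \ref{s1:ii} and \ref{s1:iii}. Condition \ref{s1:i} then holds as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eigen}}
For $k \ge 1$ let
\[
p_k = 1+\tfrac1{k+1}, \quad q_k = 2+\tfrac1k, \quad \eta_k = \eps 2^{-k}, \quad \lambda_k = \lambda(p_k,q_k,\eta_k).
\]
Start from $h_0=0$ and $S_{0,\zeta}=1$. Obtain $h_k$ and $S_{k,\zeta}$ from $h_{k-1}$ and $S_{k-1,\zeta}$ by Lemma \ref{lem:step1}, applied with $p_k$, $q_k$, $\eta_k$ and with
\[
R=k, \quad \mu = \lambda_{k+1}, \quad \delta = 1/k.
\]
We make the same choice in \ref{s1:i} at every step. By \ref{s1:ii}, the sequence $h_k$ converges uniformly, and in every $A^p(\T)$ with $p>1$, to a real (respectively, analytic) function $h$ with $\|h\|_\infty<\eps$.

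Fix $\zeta \in \C$ and $r>2$. For all large $k$ we have $r \ge q_{k-1}$ and $|\zeta| \le k-1$. Condition \ref{s1:iv} of the preceding step then gives
\[
E_{r,\lambda_k}(h_{k-1}-\zeta,S_{k-1,\zeta}) \le 1 \le \nm{S_{k-1,\zeta}}{r}.
\]
Hence by \ref{s1:iii},
\[
\nm{S_{k,\zeta}-S_{k-1,\zeta}}{r} \le 82\eta_k \nm{S_{k-1,\zeta}}{r}.
\]
Since $\sum \eta_k<\infty$, the sequence $S_{k,\zeta}$ is bounded, and then convergent, in $A^r(\T)$. Its limit $S$ lies in $\bigcap_{r>2}A^r(\T)$, and $\ft S(0)=1$. Finally, \ref{s1:iv} implies that $\nm{(h_k-\zeta)S_{k,\zeta}}{\infty} \le 1/k$ for $k \ge |\zeta|$. Using \eqref{eq:holder} we conclude that $(h-\zeta)S=0$.
\qed


\section{Cyclicity under the Bernstein--Sz\'asz condition}
\label{sec:pos}

Here we prove part \ref{B:i} of Theorem \ref{thm:B}, so we assume \eqref{eq:cj}. By \eqref{eq:szasz}, every compactly supported function in $H^\omega$ lies in $A^p(\R)$. Moreover, by \eqref{eq:szasz} and dominated convergence, \emph{a uniformly convergent sequence which is bounded in $H^\omega$ and is supported in a fixed compact set converges also in $A^p(\R)$.}

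Let $g \in L^p(\R)$ with $\ft g \in H^\omega$, and let $Z$ be the zero set of $\ft g$. Denote by $X$ the closure in $A^p(\R)$ of $\ft g \cdot C_c^\infty(\R)$, and by $X_0$ the closure of $C_c^\infty(\R \setminus Z)$. Every convolution of $g$ with an integrable kernel is in the closed span of the translates of $g$. Conversely, every translate is a limit of convolutions with kernels whose transforms are in $C_c^\infty(\R)$. Hence $X$ is the Fourier image of this closed span.

We claim that $X=X_0$. If $\chi \in C_c^\infty(\R\setminus Z)$, then $\chi/\ft g$ is a compactly supported element of $H^\omega$. Let $\phi_n$ be its mollifications. The convergence principle above gives $\phi_n \ft g \to \chi$ in $A^p(\R)$, so $X_0 \subset X$.

In the other direction, let $F = \phi\,\ft g$ with $\phi \in C_c^\infty(\R)$, and put
\[
F_\eps = F \cdot \max\{0, 1-\eps/|F|\}.
\]
Then $\omega_{F_\eps} \le \omega_F$ and $\|F-F_\eps\|_\infty \le \eps$, so $F_\eps \to F$ in $A^p(\R)$. The support of $F_\eps$ is a compact subset of $\R \setminus Z$, and mollification shows that $F_\eps \in X_0$. Thus $X \subset X_0$.

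By the Hahn--Banach theorem, $X_0 = A^p(\R)$ if and only if \eqref{eq:U} holds.
\qed


\section{Unimodular functions with a given modulus of continuity}
\label{sec:unimod}

\subsection{}
Throughout this section $1<p<2$ is fixed, $q=p/(p-1)$, and
\[
\alpha = 1/p-1/2 = 1/2-1/q.
\]
We assume that the series \eqref{eq:series} diverges. The letter $C$ denotes constants which depend only on $p$. By Lemma \ref{lem:line}, part \ref{B:ii} of Theorem \ref{thm:B} reduces to the following result.

\begin{thm}
\label{thm:unimod}
There exist $f \in A^p(\T) \cap H^\omega$ with $|f|=1$, and a nonzero $S \in A^q(\T)$, such that $fS=0$.
\end{thm}

Let us deduce Corollary \ref{cor:ON} as well. Since $|f|=1$, the translates of $\ft f$ form an orthonormal basis of $\ell^2(\Z)$, and since $fS=0$ they do not span $\ell^p(\Z)$. Let $H$ be the Haar wavelet, and put $\psi(x) = \sum \ft f(n)H(x-n)$. Then $\psi \in (L^p \cap L^\infty)(\R)$. The integer translates of $\psi$ and of $H$ are orthonormal bases of the same subspace of $L^2(\R)$, so $\psi$ is an orthonormal wavelet. The nonzero function $\sum \ft S(-n)H(x-n)$ lies in $L^q(\R)$. It annihilates $\psi(2^jx-k)$ for $j=0$ because $fS=0$, and for $j \ne 0$ by the orthogonality of the Haar functions.

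The proof of Theorem \ref{thm:unimod} uses two auxiliary functions with opposite behavior in $A^p$. The square of the first one is negligible, while the square of the second is much larger than the function itself.

\subsection{}
The divergence of \eqref{eq:series} is used only in the next lemma.

\begin{lem}
\label{lem:W}
There are a constant $K=K(p) \ge 1$ and $1/n$-periodic Lipschitz functions $W_n$, $V_n$, $n=1,2,\dots$, such that
\begin{enumerate}
\item \label{W:i} $\|W_n\|_\omega \to 0$;
\item \label{W:ii} $\nm{W_n^k\,\overline{W}_n^{\,l}}{p} \le K(k+l)\|W_n\|_\infty^{k+l-1}$ whenever $k,l \ge 0$ and $k+l \ge 1$;
\item \label{W:iii} $\nm{V_n}{q} \le K$;
\item \label{W:iv} $\nm{W_nV_n-1}{q} \to 0$.
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to find, for each $0<\eta\le1$, Lipschitz functions $W,V$ on $\T$ which satisfy \ref{W:ii}, \ref{W:iii} and
\[
\|W\|_\omega<\eta, \qquad \nm{WV-1}{q}<\eta.
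\]
We can then take $\eta = n^{-2}$ and dilate by $n$.

\emph{Choice of scales.} Let $c_j$ be as in \eqref{eq:cj}, and let $I = \{j_0,\dots,j_1\}$, where $j_0 \ge 1$. Define
\[
J = \{ j \in I : c_i \le 2^{\alpha|i-j|/2}c_j \text{ for all } i \in I\}.
\]
Given $i \in I$, choose $j \in I$ maximizing $2^{-\alpha|i-j|/2}c_j$. Then $c_i \le 2^{-\alpha|i-j|/2}c_j$, and $j \in J$ by the triangle inequality. It follows that
\[
\sum_{i \in I}c_i^p \le C\Sigma^p, \quad \text{where} \quad \Sigma := \Big(\sum_{j \in J}c_j^p\Big)^{1/p}.
\]
Thus, by choosing first $j_0$ and then $j_1$, we can make both $\gamma := \sum_{j \ge j_0}2^{-j\alpha}$ and $1/\Sigma$ as small as we wish. Put $b_j = c_j/\Sigma$ for $j \in J$, so that $\sum b_j^p=1$.

Let $\varphi \in C^1(\T)$ be a real function with $\varphi''=1$ on $(0,\frac12)$ and $\varphi''=-1$ on $(\frac12,1)$. Then $|\varphi'| \le \frac14$. We set $U_\lambda = e^{i\lambda\varphi}$ and
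\[
W = \sum_{j \in J} b_j 2^{-j\alpha} U_{2^j}, \qquad V = \sum_{j \in J} b_j^{p-1}2^{j\alpha}U_{-2^j}.
\]

\emph{Estimates of $W$.} We have $\|W\|_\infty \le \gamma$ and
\begin{equation}
\label{eq:modW}
\omega_W(\delta) \le 2\sum_{j \in J}b_j2^{-j\alpha}\min\{1,2^j\delta\}
= \frac{2}{\Sigma}\sum_{j \in J}\omega(2^{-j})\min\{1,2^j\delta\}.
\end{equation}
By \eqref{eq:quasi}, each term of the last sum is at most $2\omega(\delta)$. For $i<j$ in $J$, the definition of $J$ gives
\[
2^{-3\alpha(j-i)/2} \le \omega(2^{-j})/\omega(2^{-i}) \le 2^{-\alpha(j-i)/2}.
\]
Since $3\alpha/2<1$, the terms increase geometrically while $2^j\delta \le 1$, and decrease geometrically afterwards. The sum is therefore at most $C\omega(\delta)$. Hence $\|W\|_\omega \le \gamma + C/\Sigma$, which we may assume to be less than $\eta$.

It also follows from \eqref{eq:modW} that
\[
2^{i\alpha}\omega_W(2^{-i}) \le 2\sum_{j \in J}b_j\min\{2^{(i-j)\alpha},2^{(j-i)(1-\alpha)}\}.
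\]
The right hand side is the convolution of $\{b_j\}$ with a summable sequence, so its $\ell^p$ norm is at most $C$. For $F = W^k\,\overline W^{\,l}$ we have $\omega_F \le (k+l)\|W\|_\infty^{k+l-1}\omega_W$, and \ref{W:ii} now follows from \eqref{eq:szasz}.

\emph{Estimates of $V$ and $WV$.} For $|\lambda| \ge 1$ we have
\begin{equation}
\label{eq:vdc}
|\ft{U}_\lambda(n)| \le C\,\frac{|\lambda|^{1/2}}{|\lambda|+|n|}, \quad n \in \Z.
\end{equation}
If $|n| \le |\lambda|$, this is van der Corput's second derivative estimate \cite[Chapter V, \S 4]{Zyg59}, applied on each half of the circle. If $|n|>|\lambda|$, the phase $\lambda\varphi(t)-2\pi nt$ has derivative of modulus at least $|n|$, and one integration by parts gives the better bound $|\lambda|/n^2$.

We will also use the inequality
\begin{equation}
\label{eq:hardy}
\sum_{n \in \Z}\Big(\sum_{j \ge 0} x_j\frac{2^{j/p}}{2^j+|n|}\Big)^q \le C\sum_{j \ge 0}x_j^q, \quad x_j \ge 0.
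\end{equation}
To check it, consider the at most $2^{i+1}$ integers with $2^i \le |n|+1<2^{i+1}$. For each of them, the inner sum multiplied by $2^{i/q}$ does not exceed $\sum_j x_j\min\{2^{(i-j)/q},2^{(j-i)/p}\}$. This is again a convolution with a summable sequence.

Since $\alpha+1/2=1/p$ and $(p-1)q=p$, estimates \eqref{eq:vdc} and \eqref{eq:hardy} with $x_j = b_j^{p-1}$ give \ref{W:iii}. Next, as $\sum b_j^p=1$, we have
\[
WV-1 = \sum_{i,j \in J, \; i \ne j} b_i b_j^{p-1}2^{(j-i)\alpha}U_{2^i-2^j}.
\]
Here $|2^i-2^j|$ lies between $2^{m-1}$ and $2^m$, where $m = \max\{i,j\}$. By \eqref{eq:vdc}, the terms with $i<j$ and those with $i>j$ contribute to the $n$'th Fourier coefficient at most
\[
C\sum_{j \in J}\gamma\, b_j^{p-1}\frac{2^{j/p}}{2^j+|n|}
\qquad \text{and} \qquad
C\sum_{i \in J}2^{-i\alpha}\frac{2^{i/p}}{2^i+|n|}
\]
respectively. Hence $\nm{WV-1}{q} \le C\gamma$ by \eqref{eq:hardy}, and this is less than $\eta$ if $j_0$ is large.
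\end{proof}

We record a consequence of \ref{W:i} and \ref{W:ii}. Let $u \in A(\T)$ be fixed, and put $h = uW_n$. Expanding the exponential into its power series, we obtain
\begin{equation}
\label{eq:lin}
\nm{e^{\pm(h-\bar h)} - 1 \mp (h-\bar h)}{p} \to 0, \qquad
\nm{(e^{\pm(h-\bar h)}-1)\,h}{p} \to 0
\end{equation}
as $n \to \infty$. Indeed, both expressions involve only terms of degree at least two in $W_n$ and $\overline W_n$, so their norms are $O(\|W_n\|_\infty)$.

\subsection{}
The second function is a power of a normalized sum of independent characters. We pair it with a homogeneous part of a Riesz product. An interplay of this type between lacunary averages and Riesz products was used in \cite{LO11}.

\begin{lem}
\label{lem:PQT}
For every $\delta>0$ there are trigonometric polynomials $P,Q,T$ on $\T$ such that
\begin{enumerate}
\item $\nm{P}{p}<\delta$, $\nm{P\bar P}{p}<\delta$ and $\nm{P^2}{p}<2$;
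\item $\nm{QP^k\bar P^l}{p}<\delta$ for $k \in \{0,1\}$ and $l \in \{0,1,2\}$;
\item $\nm{T}{q}<2$ and $\nm{QT}{q}<2$;
\item $\nm{P^2QT-1}{q}<\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
By Section \ref{sec:sep}, it suffices to construct the polynomials on a torus $\T^N$. Let $z_1,\dots,z_N$ be its coordinate characters, and define
\[
Y = N^{-1/p}\sum_{j=1}^N z_j, \qquad
\tau_l = N^{-l/q}\sum_{j_1<\dots<j_l}\bar z_{j_1}\cdots\bar z_{j_l}, \qquad
w_l = (l!)^{1/q},
\]
with $\tau_0=1$. Clearly $\nm{\tau_l}{q} \to 1/w_l$ as $N \to \infty$. We claim that for fixed $k,l \ge 0$,
\begin{align}
\label{eq:fock1}
&\nm{Y^k\bar Y^l}{p} \to w_kw_l, \\
\label{eq:fock2}
&\nm{Y^k\tau_l-\tau_{l-k}}{q} \to 0 \quad \text{if } k \le l.
\end{align}

Expand $(\sum z_j)^k(\sum\bar z_j)^l$, and group the terms by the partition of the $k+l$ factors into classes with equal indices. Suppose that a partition has $s$ classes, of which $c$ contain as many factors $z_j$ as factors $\bar z_j$. Then $c \le k$ and $s+c \le k+l$. The corresponding group consists of at most $N^{s-c}$ distinct characters, each with multiplicity $O(N^c)$. So its $A^r$ norm is $O(N^{c+(s-c)/r})$.

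In $Y^k\bar Y^l$, such a group has $A^p$ norm $O(N^\beta)$ with
\[
\beta = -2\alpha c-(k+l-s-c)/p.
\]
This is negative unless all the indices are distinct. The remaining group consists of $\binom Nk\binom{N-k}{l}$ characters with coefficient $k!\,l!\,N^{-(k+l)/p}$, which proves \eqref{eq:fock1}.

In $Y^k\tau_l$ we meet, with the factor $N^{-k/p-l/q}/l!$, those groups in which the factors $\bar z_j$ have distinct indices. Their $A^q$ norms are $O(N^\beta)$ with
\[
\beta = c+(s-c)/q-k/p-l/q \le -2\alpha(k-c).
\]
This is negative unless $c=k$, that is, unless every factor $z_j$ is cancelled. The terms with $c=k$ add up to
\[
N^{-k}(N-l+1)(N-l+2)\cdots(N-l+k)\,\tau_{l-k},
\]
and \eqref{eq:fock2} follows.

Now let $m,n$ be positive integers, and put
\[
P = w_{2m}^{-1/2}\,Y^m, \qquad Q = \frac{w_{2m}}{w_{n+2m}}\,Y^n, \qquad T = w_{n+2m}\,\tau_{n+2m}.
\]
As $N \to \infty$, the norms $\nm{P^2}{p}$, $\nm{T}{q}$ and $\nm{QT}{q}$ tend to $1$, and $\nm{P^2QT-1}{q}$ tends to $0$. Moreover,
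\[
\nm{P}{p} \to \binom{2m}{m}^{-1/(2q)}, \qquad \nm{P\bar P}{p} \to \binom{2m}{m}^{-1/q}.
\]
We fix $m$ so that these two limits are less than $\delta$. The limit of $\nm{QP^k\bar P^l}{p}$ is $w_{n+km}/w_{n+2m}$ times a number which does not depend on $n$. For $k \le 1$ and $l \le 2$ it is less than $\delta$ once $n$ is large. We fix such $n$, and then take $N$ large enough.
\end{proof}

\subsection{}
An approximate solution of the equation $fS=0$ will be kept in the factored form $S = \psi\sigma$. By a \emph{triple} we mean three Lipschitz functions $(f,\psi,\sigma)$ on $\T$ with $|f|=1$. Note that Lipschitz functions belong to both $A(\T)$ and $H^\omega$. We write
\[
\kappa(f,\psi) = \max\{\nm{f\psi}{p}, \nm{\bar f\psi}{p}\}.
\]
By \eqref{eq:holder},
\begin{equation}
\label{eq:defect}
\nm{f\psi\sigma}{\infty} \le \kappa(f,\psi)\nm{\sigma}{q}.
\end{equation}
Let $K$ be the constant from Lemma \ref{lem:W}, and set $K_0 = 4K^2$.

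\begin{lem}
\label{lem:step2}
For every triple $(f,\psi,\sigma)$ and every $\eps>0$ there is a triple $(f',\psi',\sigma')$ such that
\begin{enumerate}
\item \label{s2:i} $\|f'-f\|_\omega<\eps$;
\item \label{s2:ii} $\nm{f'-f}{p}<K_0\,\kappa(f,\psi)+\eps$;
\item \label{s2:iii} $\nm{\psi'\sigma'-\psi\sigma}{q}<K_0\nm{\sigma}{q}+\eps$;
\item \label{s2:iv} $\kappa(f',\psi')<\eps$ and $\nm{\sigma'}{q}<\eps$.
\end{enumerate}
\end{lem}

\subsection{Proof of Lemma \ref{lem:step2}}
We write $\kappa = \kappa(f,\psi)$, and fix a small $\delta>0$.

\subsubsection{}
For trigonometric polynomials $P,Q,T$, put $u_1 = \psi P$ and $u_2 = P$, and consider the nine formal products
\[
M = M_1M_2, \qquad M_1 \in \{1,u_1,\bar u_1\}, \quad M_2 \in \{1,u_2,\bar u_2\}.
\]
We can choose $P,Q,T$ so that, for both signs,
\begin{align}
\label{eq:M1}
\nm{fM}{p} &< \delta && \text{for $M$ other than $1$, $u_1u_2$, $\bar u_1\bar u_2$,}\\
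\label{eq:M2}
\nm{fM}{p} &< 2\kappa+\delta && \text{for $M = u_1u_2$ and $M=\bar u_1\bar u_2$,}\\
\label{eq:M3}
\nm{f^{\pm1}QM}{p} &< \delta && \text{for $M$ other than $u_1u_2$,}
\end{align}
and also
\begin{equation}
\label{eq:M4}
\max\{\nm{\sigma T}{q}, \nm{\sigma QT}{q}\} < 2\nm{\sigma}{q}+\delta, \quad
\nm{\psi\sigma(P^2QT-1)}{q}<\delta.
\end{equation}
Indeed, each $M$ is one of $1,\psi,\bar\psi$ multiplied by a monomial in $P,\bar P$, and we have $\nm{f\bar\psi}{p} = \nm{\bar f\psi}{p} \le \kappa$. So it suffices to apply Lemma \ref{lem:PQT} with a small enough parameter, dilate the three polynomials by the same large integer, and use Lemma \ref{lem:sep}. From now on $P,Q,T$ are fixed.

\subsubsection{}
For positive integers $m,n$, let
\[
h_1 = u_1W_m, \qquad h_2 = u_2W_n, \qquad F_j = \exp(h_j-\bar h_j), \quad j=1,2.
\]
We define a new triple by
\begin{equation}
\label{eq:new}
f' = fF_1F_2, \qquad \psi' = \delta^{-1/2}(h_1h_2-1)\,Q, \qquad \sigma' = \delta^{1/2}\sigma\,TV_mV_n.
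\end{equation}
Denote by $\Lim$ the iterated upper limit $\limsup_{m \to \infty}\limsup_{n \to \infty}$. Since $H^\omega$ is a Banach algebra, Lemma \ref{lem:W}\ref{W:i} gives
\begin{equation}
\label{eq:E0}
\Lim\|f'-f\|_\omega=0.
\end{equation}

Let $g \in A(\T)$ be fixed. Two applications of Lemma \ref{lem:sep} show that
\begin{equation}
\label{eq:twice}
\Lim\nm{gW_mW_n}{p} \le K^2\nm{g}{p}, \qquad \Lim\nm{gV_mV_n}{q} \le K^2\nm{g}{q}.
\end{equation}
The first estimate remains valid if any of the factors $W_m$, $W_n$ is conjugated or omitted. By Lemma \ref{lem:W}\ref{W:iv}, used first for $n$ and then for $m$, we also have
\begin{equation}
\label{eq:one}
\Lim\nm{g\,(W_mV_mW_nV_n-1)}{q}=0.
\end{equation}

\subsubsection{}
Let $L_j^{\pm} = 1\pm(h_j-\bar h_j)$. We claim that
\begin{equation}
\label{eq:lin2}
\begin{aligned}
&\Lim\nm{(F_1F_2)^{\pm1}-L_1^\pm L_2^\pm}{p}=0, \\
&\Lim\nm{(F_1F_2)^{\pm1}h_1h_2-h_1h_2}{p}=0.
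\end{aligned}
\end{equation}
For fixed $m$, the functions $F_1^{\pm1}$ and $h_1$ are fixed elements of $A(\T)$. So by \eqref{eq:lin}, in the inner limit we may replace $F_2^{\pm1}$ by $L_2^\pm$ in the first expression, and $F_2^{\pm1}h_2$ by $h_2$ in the second. We are left with $E_mL_2^\pm$ and $E_mh_2$, where $E_m = F_1^{\pm1}-L_1^\pm$ and $E_m = (F_1^{\pm1}-1)h_1$ respectively. By Lemma \ref{lem:sep}, in both cases the inner upper limit is at most
\[
(1+2K\|u_2\|_A)\,\nm{E_m}{p}.
\]
This tends to zero as $m \to \infty$, again by \eqref{eq:lin}, and \eqref{eq:lin2} is proved.

\subsubsection{}
We can now estimate the new triple. By \eqref{eq:lin2}, the difference $f'-f$ may be replaced by $f(L_1^+L_2^+-1)$. This is a sum of eight terms, six of which are controlled by \eqref{eq:M1} and two by \eqref{eq:M2}. Using \eqref{eq:twice} we get
\begin{equation}
\label{eq:E1}
\Lim\nm{f'-f}{p} \le K^2(4\kappa+8\delta).
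\end{equation}
Similarly, $(f')^{\pm1}\psi'$ may be replaced by
\[
\delta^{-1/2}f^{\pm1}Q\,(h_1h_2-L_1^\pm L_2^\pm).
\]
The product $h_1h_2$ enters $L_1^\pm L_2^\pm$ with coefficient $+1$ \emph{for both choices of the sign}, so it cancels. The other eight terms are controlled by \eqref{eq:M3}. Together with \eqref{eq:M4} and \eqref{eq:twice}, this gives
\begin{equation}
\label{eq:E2}
\Lim\kappa(f',\psi') \le 8K^2\delta^{1/2}, \qquad
\Lim\nm{\sigma'}{q} \le K^2\delta^{1/2}(2\nm{\sigma}{q}+\delta).
\end{equation}
Finally, by \eqref{eq:new},
\[
\psi'\sigma' = \psi\sigma P^2QT \cdot W_mV_mW_nV_n - \sigma QT \cdot V_mV_n.
\]
Hence \eqref{eq:M4}, \eqref{eq:twice} and \eqref{eq:one} imply that
\begin{equation}
\label{eq:E3}
\Lim\nm{\psi'\sigma'-\psi\sigma}{q} \le \delta+K^2(2\nm{\sigma}{q}+\delta).
\end{equation}

If $\delta$ was chosen small enough, then the bounds in \eqref{eq:E0} and \eqref{eq:E1}--\eqref{eq:E3} are strictly smaller than those required in \ref{s2:i}--\ref{s2:iv}. It remains to take $m$ large, and then $n$ large.
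\qed

\subsection{Proof of Theorem \ref{thm:unimod}}
Start from the constant functions
\[
f_0=1, \qquad \psi_0 = 4K_0, \qquad \sigma_0 = (4K_0)^{-1}.
\]
For $k \ge 1$, obtain $(f_k,\psi_k,\sigma_k)$ from the preceding triple by Lemma \ref{lem:step2}, with $\eps_k = 2^{-k}(4K_0)^{-1}$. By \ref{s2:i}, \ref{s2:ii} and \ref{s2:iv}, the sequence $f_k$ converges both in $H^\omega$ and in $A^p(\T)$ to a unimodular function $f$.

Put $S_k = \psi_k\sigma_k$, so that $S_0=1$. By \ref{s2:iii} and \ref{s2:iv},
\[
\sum_{k \ge 1}\nm{S_k-S_{k-1}}{q} \le \tfrac14+(K_0+1)\sum_{k \ge 1}\eps_k \le \tfrac34.
\]
Therefore $S_k$ converges in $A^q(\T)$ to a nonzero limit $S$. By \eqref{eq:defect} we have $\nm{f_kS_k}{\infty} \le \eps_k^2$, and so $fS=0$ by \eqref{eq:holder}. This proves Theorem \ref{thm:unimod}, and with it Theorem \ref{thm:B}.
\qed

\subsection{Remarks}

1. The function $h$ in Theorem \ref{thm:eigen} cannot satisfy a H\"older condition of any positive order. This follows from Lemma \ref{lem:line} and Theorem \ref{thm:B}\ref{B:i}, applied with $p$ close to $2$.

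2. The unimodular function $f$ in Theorem \ref{thm:unimod} cannot belong to $A^r(\T)$ for all $r>1$. Indeed, if $f \in A^r(\T)$ and $2/r+1/q \ge 2$, then by Young's inequality the convolution defining $\bar f f S$ converges absolutely, and we would have $S = \bar f(fS)=0$.

3. We do not know whether, in such examples, multiplication by $f$ can be a bounded operator on $A^p(\T)$. In other words, must a bounded convolution operator on $\ell^p(\Z)$, $1<p<2$, with a continuous zero-free symbol have dense range?


\end{document}
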